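\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Bl}{\operatorname{Bl}}

\begin{document}
\title{On non-projective limits of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\let\thefootnote\relax
\footnote{\textbf{Key words:} Fano manifold, global deformation, Moishezon manifold, simultaneous resolution.
\textbf{A.M.S. classification:} 14J45, 32G05, 32J18, 14E15.}}

\noindent{\bf Abstract:} In every even dimension $n\geq 4$, we construct a smooth family of Fano manifolds of Picard number one whose limit is a smooth compact complex manifold which is not K\"ahler. This answers in the negative the question whether global deformations of Fano manifolds of Picard number one are Fano.

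\section*{Introduction}

By a \emph{family} we always mean a proper holomorphic submersion $f:\cX\to\Delta$, with connected fibres $X_t=f^{-1}(t)$, onto a disc centred at the origin. The map $f$ is not assumed to be projective. The fibre $X_0$ is called a \emph{limit}, or a \emph{global deformation}, of the $X_t$, $t\neq0$. It has been known since Hironaka \cite{Hir62} that a limit of projective manifolds need not be K\"ahler, and Li \cite{Li26} has recently given such examples with canonically polarized general fibres.

For Fano manifolds of Picard number one, the known results point the other way. A limit of projective spaces is a projective space (Siu \cite{Siu89}), and a limit of quadrics of dimension at least three is a quadric (Hwang \cite{Hwa95}). In dimension three, such statements follow from the study by Koll\'ar \cite{Kol91} and Nakamura \cite{Nak96} of Moishezon manifolds homeomorphic to $\PP^3$, to a quadric or to a cubic. Dorsch \cite{Dor14} treated quartic double solids and intersections of two quadrics in $\PP^5$. These results lead to the following question, which is recorded in \cite{Dor14}.

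\medskip

\noindent{\bf Question:} is every global deformation of Fano manifolds of Picard number one again a Fano manifold?

\medskip

A positive answer would, for instance, remove the K\"ahler hypothesis from the rigidity theorem of Hwang and Mok for irreducible Hermitian symmetric spaces of compact type \cite{HM98}. \emph{We show that the answer is negative in every even dimension $n\geq4$: there is a family of Fano $n$-folds of Picard number one whose limit contains a smooth rational curve homologous to zero.} This limit is neither K\"ahler nor an algebraic variety, although a single blow-up makes it projective.

\medskip

\noindent{\bf Notation.} \emph{For a vector space $E$, we write $\PP(E)$ for the space of lines in $E$. The blow-up of $X$ along $Z$ is $\Bl_Z(X)$, and $N_{Z/X}$ is the normal bundle.}

\medskip

Here is the plan. The first part collects the topological facts that we use. In the second, we check that a general function on the cone over $\PP^a\times\PP^a$ becomes a submersion on a small resolution of this cone. This local fact is classical. The problem is to meet it in a degeneration of Fano manifolds in which no global divisor distinguishes the two small resolutions. The Fano manifolds that serve this purpose were discovered by Ottem and Rennemo \cite{OR23}, as examples with torsion in their third cohomology group. We go through their construction in the third part, in a form which gives explicit local equations. The main result, Theorem~A, is stated and proved in the fourth part, where we also show that the limit has no smooth K\"ahler model isomorphic to it in codimension one. In the last part we deduce examples of Picard number one with trivial or ample canonical bundle.

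\section{Topological preliminaries}

\subsection{Fibres of a family}

By Ehresmann's theorem a family is differentiably trivial, so the inclusion of each fibre in $\cX$ is a homotopy equivalence. We use these inclusions to identify the homology and cohomology groups of all the fibres. If $\cL$ is a line bundle on $\cX$, the classes $c_1(\cL_{|X_t})$ correspond to one another.

\subsection{The Lefschetz theorem, after Goresky and MacPherson}

We need the following case of \cite{GM88}, Part II, \S\S1.1 and 5.1.

\medskip

\noindent{\bf Theorem.} \emph{Let $U$ be a smooth connected complex algebraic variety, and let $\delta:U\to\PP^N$ be a morphism with finite fibres, not necessarily proper. Let $H\subset\PP^N$ be a general linear subspace of codimension $c<\dim U$. Then $\pi_i(\delta^{-1}(H))\to\pi_i(U)$ is bijective for $i<\dim U-c$.}

\subsection{A criterion of non-projectivity}

\begin{prop}
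Let $\cX\to\Delta$ be a family and $\cL$ a line bundle on $\cX$ whose first Chern class spans $H^2(X_t,\QQ)$ for some $t$. Suppose that $X_0$ contains an irreducible compact curve $C$ with $\cL\cdot C=0$.

Then the class of $C$ in $H_2(X_0,\ZZ)$ is torsion. Moreover, $X_0$ is not K\"ahler, and is not the analytic space of an algebraic variety.
\end{prop}

\noindent{\bf Proof.} By \S1.1, $c_1(\cL)$ spans $H^2(X_0,\QQ)$. So every class of degree two vanishes on $C$, and $[C]$ is torsion. This excludes a K\"ahler form, whose integral over $C$ would be positive.

If $X_0$ were an algebraic variety, we could choose an affine open set meeting $C$. Its complement would be a divisor $D$ which does not contain $C$, but which meets $C$ because $C$ is complete. This gives $D\cdot C>0$, a contradiction.\qed

\section{A criterion for simultaneous resolution}

Let $F$ be a vector space of dimension $a+1\geq2$, and let
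$$\cC=\{u\otimes v \mid u,v\in F\}\subset F\otimes F$$
be the cone over the Segre variety $\PP(F)\times\PP(F)$. Put
$$\tilde\cC=\{([u],w)\in\PP(F)\times(F\otimes F)\mid w\in u\otimes F\}.$$
This is the total space of the bundle $\cO(-1)\otimes F$ on $\PP(F)$, so it is a manifold of dimension $2a+1$. Let $P\simeq\PP^a$ be its zero section. The projection $\nu:\tilde\cC\to\cC$ is proper, sends $P$ to the vertex, and is an isomorphism elsewhere. We also have
\begin{equation}\label{blow}
\Bl_P(\tilde\cC)=\{([u],[v],w)\mid w\in\CC\, u\otimes v\}=\Bl_0(\cC).
\end{equation}
Linear forms on $F\otimes F$ will be viewed as bilinear forms on $F$.

\begin{prop}
Let $\tau$ be a holomorphic function near the origin of $F\otimes F$, with $\tau(0)=0$. Suppose that its differential at the origin is a non-degenerate bilinear form $\beta$.

Then $\tau\circ\nu$ vanishes on $P$ and is a submersion at each point of $P$. The normal bundle of $P$ in the hypersurface $\{\tau\circ\nu=0\}$ is isomorphic to $\Omega^1_P$.
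\end{prop}

\noindent{\bf Proof.} The function vanishes on $P$ because $\nu(P)=\{0\}$. At $[u]\in P$, its differential along the fibre $u\otimes F$ is the linear form $u\otimes v\mapsto\beta(u,v)$. This form is non-zero, since $\beta$ is non-degenerate.

The normal bundle in question is the kernel of the resulting map $\cO(-1)\otimes F\to\cO$. When $F$ is identified with $F^*$ by $\beta$, this is the evaluation map of the Euler sequence, whose kernel is $\Omega^1_P$.\qed

\medskip

\noindent{\bf Remark:} for $a=1$ this is Atiyah's simultaneous resolution of a surface node \cite{Ati58}. For $a\geq2$ it is the local picture which relates a Mukai flop to a standard flop of a one-parameter deformation, see Huybrechts \cite{Huy97}.

\section{The manifolds of Ottem and Rennemo}

The varieties of this part are studied in \cite{OR23} as double covers of loci of symmetric matrices of rank at most four. Proposition~3 is due to Ottem and Rennemo, and the type of singularity found in Proposition~4 is also known from their work. We give proofs in terms of $2\times2$ matrices of linear forms, because we need the equations of the linear sections near a singular point.

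\subsection{Matrices of linear forms}

Fix an integer $m\geq5$ and a vector space $E$ with basis $z_1,\dots,z_m$. We think of the elements of $E$ as linear forms. Let $V$ be the $4m$-dimensional space of matrices
$$M=\begin{pmatrix}x&u\\ v&y\end{pmatrix},\qquad x,y,u,v\in E.$$
The seven-dimensional group $G=(\GL_2\times\GL_2)/\CC^*$, where $\CC^*$ is embedded diagonally as scalars, acts on $V$ by $(g,h)\cdot M=gMh^{-1}$. The determinant
$$\det M=xy-uv\in S^2E$$
is multiplied under this action by the character $\chi(g,h)=\det g/\det h$. Let
$$Y=\operatorname{Proj}\bigoplus_{k\geq0}\CC[V]^{G,\chi^k}$$
be the quotient defined by the semi-invariants of weights $\chi^k$. It is a normal projective variety, and a good quotient of the open set $V^{ss}$ of semistable points.

A point of $V$ is a representation, of dimension vector $(2,2)$, of the quiver with two vertices and $m$ parallel arrows. In this case King's results \cite{Kin94} say the following.
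\begin{enumerate}
\item[$\bullet$] A matrix fails to be semistable exactly when its orbit contains a matrix with a zero row or a zero column.
\item[$\bullet$] It fails to be stable exactly when its orbit contains a matrix with a zero entry.
\item[$\bullet$] The closed orbits of $V^{ss}$ are those of the stable matrices and those of the matrices $\diag(x,y)$ with $x,y\neq0$.
\end{enumerate}
A stable representation has only scalar automorphisms. Hence $G$ acts freely on the set $V^s$ of stable points, and $V^s$ is a principal $G$-bundle over a smooth open subset $Y^s$ of $Y$. In particular $\dim Y=4m-7$.

Put $\Sigma=Y\setminus Y^s$. This is the image of the morphism
$$\sigma:\PP(E)\times\PP(E)\to Y,\qquad ([x],[y])\mapsto[\diag(x,y)],$$
which is symmetric in its two arguments. Thus $\dim\Sigma\leq2m-2$.

\begin{lemm}
The determinant defines a finite morphism $\delta:Y\to\PP(S^2E)$. For non-zero $p,q\in E$, the only point of $Y$ above $[pq]$ is $\sigma([p],[q])$.
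\end{lemm}

\noindent{\bf Proof.} Suppose that $xy=uv$. If an entry of $M$ vanishes, then a row or a column vanishes. Otherwise, by unique factorization, $x$ is proportional to $u$ or to $v$, and then the two columns or the two rows are proportional. In all cases the orbit of $M$ contains a matrix with a zero row or column.

So $\det M\neq0$ on $V^{ss}$, and $\delta$ is a morphism. The preimage of the complement of a hyperplane is a standard affine open subset of $Y$. Hence $\delta$ is affine and proper, and so finite.

Now suppose that $\det M=pq$, and apply the first paragraph to $M$ modulo $p$. After moving $M$ in its orbit, both entries of some row or column are multiples of $p$. One more column or row operation produces a zero entry. So $M$ is not stable, and its image in $Y$ is some $\sigma([x],[y])$ with $[xy]=[pq]$. We conclude by unique factorization.\qed

\medskip

Let $L=\delta^*\cO(1)$, an ample line bundle on $Y$. A symmetric bilinear form $Q$ on $E$ is a linear form on $S^2E$. It defines a section $s_Q$ of $L$, which corresponds to the semi-invariant $Q(x,y)-Q(u,v)$. These semi-invariants have no common zero on $V^s$, so $L_{|Y^s}$ is the line bundle associated with the character $\chi$.

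\subsection{Smooth linear sections}

\begin{lemm}
The canonical bundle of $Y^s$ is $L^{-2m}$. Moreover $Y^s$ is simply connected, and
$$H_2(Y^s,\ZZ)\simeq\ZZ\oplus\ZZ/2\ZZ,\qquad H^2(Y^s,\ZZ)=\ZZ\, c_1(L).$$
\end{lemm}

\noindent{\bf Proof.} The tangent bundle of $Y^s$ is the quotient of the bundle associated with the representation $V$ by the bundle associated with the adjoint representation. The determinant of the first representation is $\chi^{2m}$, and that of the second is trivial. This gives the canonical bundle.

A matrix $\sum z_iM_i$ is not stable exactly when there are lines $A,B\subset\CC^2$ with $M_i(A)\subset B$ for all $i$. For given $A$ and $B$ these matrices form a space of dimension $3m$. Hence $V\setminus V^s$ has dimension at most $3m+2$, and codimension at least $m-2\geq3$. It follows that $V^s$ is $2$-connected.

Since $G$ is connected, the homotopy sequence of the bundle $V^s\to Y^s$ gives $\pi_1(Y^s)=0$ and
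$$H_2(Y^s,\ZZ)=\pi_2(Y^s)=\pi_1(G)=\ZZ^2/\ZZ(2,2).$$
Here $\pi_1(\GL_2)$ is identified with $\ZZ$ by the determinant. Up to sign, $c_1(L)$ is the homomorphism induced by $\chi$ on $\pi_1(G)$, namely $(i,j)\mapsto i-j$. This homomorphism generates $\operatorname{Hom}(\pi_1(G),\ZZ)=H^2(Y^s,\ZZ)$.\qed

\begin{prop}
Let $X\subset Y$ be the scheme of common zeros of $2m-1$ sections of the form $s_Q$. Suppose that $X$ is contained in $Y^s$ and is smooth of pure dimension $2m-6$.

Then $X$ is a connected, simply connected Fano manifold, $-K_X=L_{|X}$, and
$$H_2(X,\ZZ)\simeq\ZZ\oplus\ZZ/2\ZZ,\qquad \Pic(X)=H^2(X,\ZZ)=\ZZ\,c_1(L).$$
\end{prop}

\noindent{\bf Proof.} By Lemma~2 and adjunction, $-K_X=L_{|X}$, which is ample.

Consider the $(2m-1)$-tuples of forms whose sections have no common zero on $\Sigma$ and meet transversally on $Y^s$. Since $Y$ is projective, they form a Zariski open subset of a vector space, and this subset is therefore connected. The corresponding zero schemes are the fibres of a proper submersion, whose total space maps to $Y^s$. By Ehresmann's theorem, it is enough to prove the topological assertions for a general tuple.

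For such a tuple we apply \S1.2 to $\delta:Y^s\to\PP(S^2E)$. As $2m-6\geq4$, the inclusion $X\subset Y^s$ is bijective on $\pi_0$, $\pi_1$ and $\pi_2$. The assertions then follow from Lemma~2 and the Hurewicz theorem. Finally, $\Pic(X)=H^2(X,\ZZ)$ by Kodaira vanishing.\qed

\subsection{Local equations at a point of $\Sigma$}

Put $M_0=\diag(z_1,z_2)$, and let $o\in\Sigma$ be its image. Put also
$$F=\langle z_3,\dots,z_m\rangle,\qquad E_1=\CC z_2\oplus F,\qquad E_2=\CC z_1\oplus F.$$
Let $\cC\subset F\otimes F$ be the cone of \S2, so that $a=m-3$. For a symmetric bilinear form $Q$ on $E$, we write $Q(w)$ for the linear form on $F\otimes F$ such that $Q(u\otimes v)=Q(u,v)$.

\begin{prop}
The analytic germ $(Y,o)$ is isomorphic to the germ at the origin of $E_1\times E_2\times\cC$, with coordinates $(x',y',w)$. Under this isomorphism $\Sigma$ is the set $\{w=0\}$. In a suitable local trivialization of $L$, we have for every $Q$
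\begin{equation}\label{local}
s_Q=Q(z_1+x',z_2+y')-Q(w).
\end{equation}
\end{prop}

\noindent{\bf Proof.} The stabilizer of $M_0$ in $G$ is the group $T\simeq\CC^*$ formed by the classes of the pairs $g=h=\diag(\lambda,1)$. The tangent space to the orbit of $M_0$ consists of the matrices $\xi M_0-M_0\eta$, with $\xi$ and $\eta$ constant matrices. It is therefore
$$\begin{pmatrix}\langle z_1\rangle&\langle z_1,z_2\rangle\\ \langle z_1,z_2\rangle&\langle z_2\rangle\end{pmatrix}.$$
A $T$-stable complement is
$$N=\left\{\begin{pmatrix}x'&u\\ v&y'\end{pmatrix}\ \Big|\ x'\in E_1,\ y'\in E_2,\ u,v\in F\right\}.$$
The action of $T$ on $N$ is $(x',y',u,v)\mapsto(x',y',\lambda u,\lambda^{-1}v)$. Hence $N/\!\!/T=E_1\times E_2\times\cC$, with $w=u\otimes v$.

Choose a form $Q'$ with $Q'(z_1,z_2)\neq0$. The orbit of $M_0$ is closed in the invariant affine open subset of $V$ where the semi-invariant defined by $Q'$ does not vanish. The quotient of this subset is a neighbourhood of $o$ in $Y$. By Luna's slice theorem \cite{Lun73}, the map $M'\mapsto M_0+M'$ induces an \'etale morphism from a neighbourhood of the origin in $N/\!\!/T$ to $Y$. This is the required isomorphism of germs. Formula (\ref{local}) follows from
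$$\det(M_0+M')=(z_1+x')(z_2+y')-uv.$$

Finally, $\sigma$ is proper and symmetric, and $\sigma^{-1}(o)$ consists of $([z_1],[z_2])$ and $([z_2],[z_1])$. So the points of $\Sigma$ near $o$ are the images of the matrices $\diag(z_1+x',z_2+y')$ with $x'\in E_1$ and $y'\in E_2$ small. These are the points where $w=0$.\qed

\section{Construction of non-projective limits}

In this part $n\geq4$ is an even integer. We keep the notation of \S3 with
$$m=\frac n2+3,\qquad\mbox{so that}\qquad n=2m-6=2a.$$

\noindent{\bf Theorem A.} \emph{For every even integer $n\geq4$ there is a family $f:\cX\to\Delta$ of compact complex manifolds of dimension $n$ with the following properties.}
\begin{enumerate}
\item[$\bullet$] \emph{For $t\neq0$, $X_t$ is a Fano manifold and $\Pic(X_t)=\ZZ\,K_{X_t}$.}
\item[$\bullet$] \emph{The limit $X_0$ contains a submanifold $P\simeq\PP^{n/2}$ with $N_{P/X_0}\simeq\Omega_P^1$, and every smooth conic of $P$ has class zero in $H_2(X_0,\ZZ)$. In particular $X_0$ is not Fano; it is neither K\"ahler nor an algebraic variety.}
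\item[$\bullet$] \emph{The bundle $-K_{X_0}$ is generated by its global sections, and $\Bl_P(X_0)$ is projective.}
\end{enumerate}

\medskip

\noindent{\bf Comments.}
\begin{enumerate}
\item[(i)] The limit $X_0$ is a non-projective Moishezon manifold which is diffeomorphic to a Fano manifold of Picard number one. This should be compared with the results of \cite{Kol91} and \cite{Nak96}.
\item[(ii)] The construction gives only even dimensions. A product with $\PP^1$ gives non-K\"ahler limits of Fano manifolds in odd dimensions $n\geq5$, but of Picard number two. We make no claim about Picard number one in odd dimensions.
\item[(iii)] The $X_t$ have torsion in their homology, so they are not rational homogeneous. The theorem does not decide whether the K\"ahler hypothesis in \cite{HM98} is needed.
\end{enumerate}

\medskip

The defect of $X_0$ cannot be repaired by flops.

\medskip

\noindent{\bf Corollary B.} \emph{No bimeromorphic map from $X_0$ to a compact K\"ahler manifold is an isomorphism in codimension one.}

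\medskip

\noindent{\bf Proof.} By \S1.1, $X_0$ is simply connected and $c_1(X_0)$ generates $H^2(X_0,\ZZ)\simeq\ZZ$. The projective manifold $\Bl_P(X_0)$ is then simply connected too, so $H^1(X_0,\cO)=H^1(\Bl_P(X_0),\cO)=0$. Hence $\Pic(X_0)=\ZZ\,K_{X_0}$.

Let $\psi:X_0\dashrightarrow X'$ be a map as in the statement. The manifold $X'$ is K\"ahler and Moishezon, hence projective \cite{Moi67}. The strict transform of a very ample divisor of $X'$ is a non-zero effective divisor, so it belongs to $|-kK_{X_0}|$ for some $k>0$. By Hartogs' theorem the two complete linear systems correspond, and so $\psi$ is given by $|-kK_{X_0}|$.

This system has no base point, so $\psi$ is a morphism. Its Jacobian determinant has no zero outside a set of codimension two, hence no zero at all. Thus $\psi$ is an isomorphism, which is impossible since $X_0$ is not K\"ahler.\qed

\bigskip

\noindent{\bf We now prove Theorem A.} We let a linear section of $Y$ move until it passes through $o$, and we then resolve the total space.

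\subsection{A linear section through $o$}

Let $\cH$ be the space of symmetric bilinear forms $Q$ on $E$ such that $Q(z_1,z_2)=0$. For $Q\in\cH$, define a linear form $\partial Q$ on the $(2m-2)$-dimensional space $E_1\times E_2$ by
$$\partial Q(x',y')=Q(x',z_2)+Q(z_1,y').$$
Formula (\ref{local}) becomes
\begin{equation}\label{local2}
s_Q=\partial Q(x',y')+Q(x',y')-Q(w)\qquad(Q\in\cH).
\end{equation}

\begin{lemm}
There are forms $Q_0,\dots,Q_{2m-2}\in\cH$ such that, with $s_j=s_{Q_j}$:
\begin{enumerate}
\item[(a)] the $2m-1$ sections $s_j$ meet transversally at each of their common zeros in $Y^s$;
\item[(b)] their only common zero in $\Sigma$ is $o$;
\item[(c)] $\partial Q_1,\dots,\partial Q_{2m-2}$ form a basis of $(E_1\times E_2)^*$;
\item[(d)] $\partial Q_0=0$, and the restriction of $Q_0$ to $F$ is non-degenerate.
\end{enumerate}
\end{lemm}

\noindent{\bf Proof.} We show that a general subspace $\Lambda\subset\cH$ of dimension $2m-1$ has such a basis. Conditions (a) and (b) depend only on $\Lambda$. By Lemma~1, the only base point of the linear system defined by $\cH$ is $o$. So (a) follows from Bertini's theorem on the smooth variety $Y^s$. Condition (b) holds because the system has no base point on $\Sigma\setminus\{o\}$, which has dimension less than $2m-1$.

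The coefficients of $\partial Q$ are the numbers $Q(z_i,z_2)$ for $i\neq1$ and $Q(z_1,z_j)$ for $j\neq2$. They can be chosen independently, so $\partial:\cH\to(E_1\times E_2)^*$ is surjective. Its kernel consists of the forms whose radical contains $z_1$ and $z_2$. Restriction identifies this kernel with the space of all symmetric forms on $F$.

Consider the subspaces $\Lambda$ on which $\partial$ is surjective, and for which the line $\Lambda\cap\ker\partial$ is spanned by a form non-degenerate on $F$. They form a Zariski open subset of the Grassmannian. This subset is not empty: take the span of one such form of $\ker\partial$ and of lifts of a basis of $(E_1\times E_2)^*$. Every $\Lambda$ in this subset has a basis satisfying (c) and (d).\qed

\medskip

Choose one more symmetric form $Q_\infty$, with $Q_\infty(z_1,z_2)=-1$, and put $s_\infty=s_{Q_\infty}$. Let $\bar\cX\subset Y\times\CC$ be the subscheme defined by
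$$s_1=\dots=s_{2m-2}=0,\qquad s_0=t\,s_\infty,$$
where $t$ is the coordinate on $\CC$. The projection $\bar f:\bar\cX\to\CC$ is projective. We denote its fibres by $\bar X_t$, and we still write $o$ for the point $(o,0)$.

By (a) and (b), at every point of $\bar X_0\setminus\{o\}$ the space $\bar\cX$ is smooth and $\bar f$ is a submersion, of relative dimension $(4m-7)-(2m-1)=n$.

\subsection{Resolution of the total space}

\begin{lemm}
The coordinate $w$ induces an isomorphism of germs $(\bar\cX,o)\simeq(\cC,0)$. Under this isomorphism, $\bar f$ is the restriction of a holomorphic function $\tau$ defined near the origin of $F\otimes F$ and satisfying
$$\tau(w)=Q_0(w)+O(|w|^2).$$
\end{lemm}

\noindent{\bf Proof.} Since $s_\infty(o)\neq0$, the equation $s_0=t\,s_\infty$ only expresses $t$ as $s_0/s_\infty$ near $o$.

Use formula (\ref{local}) to regard all the sections as functions on the vector space $E_1\times E_2\times(F\otimes F)$. By (\ref{local2}), condition (c) and the implicit function theorem, the equations $s_1=\dots=s_{2m-2}=0$ define near the origin the graph
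$$(x',y')=\gamma(w)$$
of a holomorphic map $\gamma$ with $\gamma(0)=0$. Imposing $w\in\cC$ gives the first assertion.

On this graph, condition (d) gives
$$s_0=Q_0(x',y')-Q_0(w)=-Q_0(w)+O(|w|^2),$$
because $x'$ and $y'$ are both $O(|w|)$. We also have $s_\infty=-1+O(|w|)$. The function $\tau=s_0/s_\infty$ has the stated form.\qed

\medskip

Identify a neighbourhood of $o$ in $\bar\cX$ with a neighbourhood $U$ of the vertex in $\cC$, and replace $U$ by $\nu^{-1}(U)\subset\tilde\cC$. We obtain a complex space $\cX$ with a proper map $\varphi:\cX\to\bar\cX$. The map $\varphi$ is an isomorphism over the complement of $o$, and $P=\varphi^{-1}(o)$ is isomorphic to $\PP^{n/2}$. Put $f=\bar f\circ\varphi$.

The form $Q_0$ is non-degenerate on $F$. By Lemma~4 and Proposition~2, the space $\cX$ is smooth of dimension $n+1$ along $P$, the map $f$ is a submersion there, and $N_{P/X_0}\simeq\Omega^1_P$. Together with the end of \S4.1, this shows that $f$ is a submersion of relative dimension $n$ at every point of $X_0$. Since $f$ is proper, the same is true over a small disc $\Delta$ centred at the origin. From now on we restrict $\cX$ to this disc.

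\subsection{The general fibre}

The closed set $\bar\cX\cap(\Sigma\times\CC)$ is proper over $\CC$. By (b), it meets $\bar X_0$ only at $o$. By Proposition~4 and Lemma~4, the point $o$ is isolated in this set, since $\Sigma$ is given there by $w=0$. After shrinking $\Delta$, we may therefore assume that $\bar X_t\subset Y^s$ for all $t\in\Delta\setminus\{0\}$.

For such $t$, the fibre $X_t=\bar X_t$ is smooth of dimension $2m-6$. It is the zero scheme of the sections associated with $Q_0-tQ_\infty,Q_1,\dots,Q_{2m-2}$. By Proposition~3, $X_t$ is a Fano manifold with $\Pic(X_t)=\ZZ\,K_{X_t}$. In particular it is connected, so all the fibres are connected and $f$ is a family.

\subsection{The central fibre}

Let $\cL$ be the pull-back of $L$ to $\cX$. It is generated by global sections, and it is trivial on $P$ because $P$ is mapped to the point $o$. By Proposition~3 and \S1.1,
$$H^2(X_0,\ZZ)=\ZZ\,c_1(\cL),\qquad H_2(X_0,\ZZ)\simeq\ZZ\oplus\ZZ/2\ZZ.$$

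Apply Proposition~1 to a line $\ell\subset P$. It shows that $X_0$ is neither K\"ahler nor an algebraic variety, and that $[\ell]$ is torsion. Hence $2[\ell]=0$. Now $2[\ell]$ is the class of any smooth conic of $P$, and such conics exist because $\dim P\geq2$.

The open set $X_0\setminus P=\bar X_0\setminus\{o\}$ is a transverse intersection of $2m-1$ sections of $L$ in $Y^s$. By Lemma~2 and adjunction, $-K_{X_0}$ and $\cL$ are isomorphic on this set. Since $P$ has codimension $n/2\geq2$ in $X_0$, the isomorphism extends to $X_0$. So $-K_{X_0}$ is generated by its global sections.

Finally, (\ref{blow}) gives $\Bl_P(\cX)=\Bl_o(\bar\cX)$ over $\Delta$. The manifold $\Bl_P(X_0)$ is the strict transform of $X_0$. It is therefore a closed analytic subspace of the central fibre of the projective morphism $\Bl_o(\bar\cX)\to\CC$, and so it is projective. This completes the proof of Theorem~A.\qed

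\section{Further examples}

Double covers give the same phenomenon, still with Picard number one, for the other two signs of the canonical bundle.

\medskip

\noindent{\bf Corollary C.} \emph{Let $n\geq4$ be even and let $k\geq0$ be an integer. There is a family $\cX'\to\Delta$ of simply connected manifolds of dimension $n$ such that:}
\begin{enumerate}
\item[$\bullet$] \emph{for $t\neq0$, $X'_t$ is projective, $\Pic(X'_t)$ is generated by an ample bundle $A_t$, and $K_{X'_t}=A_t^{k}$;}
\item[$\bullet$] \emph{$X'_0$ contains a smooth rational curve homologous to zero.}
\end{enumerate}

\medskip

\noindent{\bf Proof.} Take a general hypersurface of degree $2k+2$ in $\PP(S^2E)$, and let $\mathcal B\subset\cX$ be its inverse image. The hypersurface misses $\delta(o)$. So the central fibre $B_0$ of $\mathcal B$ is disjoint from $P$, and it is smooth by Bertini's theorem. After shrinking $\Delta$, the divisor $\mathcal B$ is smooth over $\Delta$.

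Let $\pi:\cX'\to\cX$ be the double cover branched along $\mathcal B$, constructed in the total space of $\cL^{k+1}$. Then $\cX'\to\Delta$ is a family. For $t\neq0$, the bundle $A_t=\pi^*\cL_{|X_t}$ is ample, and the ramification formula gives $K_{X'_t}=A_t^{-1}\otimes A_t^{k+1}=A_t^k$.

For $t\neq0$, the ramification divisor $R_t\subset X'_t$ and the branch divisor $B_t\subset X_t$ are smooth ample divisors of dimension $n-1\geq3$, and $\pi$ identifies them. Apply the classical Lefschetz hyperplane theorem to both. It shows that $\pi:X'_t\to X_t$ induces isomorphisms on $\pi_1$, on $H_2(\,\cdot\,,\ZZ)$ and on $H^2(\,\cdot\,,\ZZ)$. Thus $X'_t$ is simply connected and $A_t$ generates $\Pic(X'_t)$.

By \S1.1, the map $H_2(X'_0,\ZZ)\to H_2(X_0,\ZZ)$ is also an isomorphism. A smooth conic of $P$ misses the branch divisor, so it lifts isomorphically to $X'_0$. Its class in $X_0$ is zero, and hence so is the class of the lift.\qed

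\end{document}
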